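\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\RR{\mathbb{R}}
\def\dd{\mathrm{d}}
\def\XX{\mathcal{X}^p}
\def\ee{\mathfrak{e}}
\def\sm{\mathfrak{s}}
\def\uE{u^{\mathrm E}}

\title[Generic non-uniqueness next to Yudovich's theorem]{Generic non-uniqueness next to Yudovich's theorem for the 2D Euler and $\alpha$-SQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Yudovich's theorem, every bounded and integrable vorticity generates exactly one weak solution of the 2D Euler equation. We show that uniqueness fails for generic data when either the equation or the class of data is made slightly more singular.

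For the $\alpha$-SQG equation with small $\alpha>0$, the data that generate a continuum of weak solutions contain an open and dense subset of $L^1\cap L^\infty(\RR^2)$. For the Euler equation the same is true in $L^1\cap L^{p,\infty}(\RR^2)$ for every large finite $p$. There is no forcing, no symmetry is imposed, and the solutions separate immediately after the initial time.

The proof inserts a sequence of unstable vortex rings at a Lebesgue point of an arbitrary datum. Consecutive rings are almost in resonance, and this lets a winding number pass from arbitrarily small scales to a fixed scale in a way that survives all small perturbations of the datum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with uniqueness for the unforced active scalar equations
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad &(x,t)\in\RR^2\times\RR_+,\\
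u=\nabla^\perp(-\Delta)^{-1}m(\Lambda)\omega,\\
\omega|_{t=0}=\omega_0,
\end{cases}
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$. Three choices of the symbol $m$ have received most of the attention.
\begin{itemize}
\item \textit{The 2D Euler equation}, $m\equiv1$. Yudovich \cite{Yud} proved global existence and uniqueness of weak solutions for all $\omega_0\in L^1\cap L^\infty$.
\item \textit{Loglog-Euler type equations} \cite{CCW,Elg}, where $m$ is unbounded but $\int_2^\infty\frac{\dd r}{r(\log r)m(r)}=\infty$. Tan, Xue and Xue \cite[Theorem 1.1]{TXX} extended Yudovich's theorem to this class, under mild regularity assumptions on $m$.
\item \textit{The $\alpha$-SQG equation}, $m(r)=r^\alpha$. The integral above converges, and Yudovich's argument is not available. For small $\alpha>0$, patches in the half-plane form singularities \cite{KRYZ}; see \cite{MTXX} for slowly growing symbols.
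\end{itemize}
In this paper $m(r)=r^\alpha$ with $\alpha\geq0$. After multiplying $\omega$ by a constant, the velocity is
\begin{equation}\label{eq:BS}
u=u[\omega]\triangleq K_\alpha*\omega,\qquad K_\alpha(x)=\frac{x^\perp}{2\pi|x|^{2+\alpha}},\qquad x^\perp=(-x_2,x_1).
\end{equation}

Much is now known about the failure of uniqueness outside Yudovich's setting. Vishik \cite{Vis,ABC} proved it for the forced Euler equation with vorticity in $L^p$, $p<\infty$. Castro, Faraco, Mengual and Solera \cite{CFMS} proved it for the forced $\alpha$-SQG equation with $0\le\alpha\le1$. For the unforced SQG equation, convex integration gives non-unique solutions of low regularity \cite{BSV,BJN}, which are far from being bounded. Very recently the force was removed for the Euler equation with unbounded vorticity by Coiculescu \cite{Co1,Co2}, by Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, and by Choi \cite{Choi}. These works construct special data with infinitely many scales.

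In the other direction, uniqueness is known to be generic in several separable spaces. See \cite[Chapter 4]{Lions} for the 2D Euler equation with velocity in $L^2$, and \cite{Gen} for the critical dissipative SQG equation. One could therefore hope that non-uniqueness requires finely tuned data, and that Yudovich's theorem remains true for most data when the equation is changed a little. This leads to the following question.
\begin{quote}
\textit{Just beyond the range of Yudovich's theorem, is non-uniqueness the exception or the rule?}
\end{quote}

We show that it is the rule. For $p\in(2,\infty]$ set
\[
|f|_p\triangleq\sup_{0<|D|<\infty}|D|^{\frac1p-1}\int_D|f|\,\dd x,\qquad \|f\|_{\XX}\triangleq\|f\|_{L^1}+|f|_p .
\]
The corresponding Banach space $\XX$ is $L^1\cap L^{p,\infty}$ for $p<\infty$, and it is the Yudovich class $L^1\cap L^\infty$ for $p=\infty$. The number
\[
\kappa\triangleq\alpha+\tfrac2p
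\]
measures the distance from Yudovich's theorem, which is the case $\kappa=0$. We call $\omega_0\in\XX$ a \emph{branching datum} if, for every $T>0$, it generates a continuum of global weak solutions (Definition \ref{def:weak}) whose restrictions to $[0,T]$ are pairwise distinct.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa_0>0$ with the following property. Let $\alpha\geq0$ and $p\in(2,\infty]$ satisfy $0<\alpha+\frac2p\leq\kappa_0$. Then there is $c=c(\alpha,p)>0$ such that every ball of radius $r>0$ in $\XX$ contains a ball of radius $cr$ which consists of branching data for \eqref{eq:main}--\eqref{eq:BS}. The solutions in question satisfy $\|\omega(t)\|_{L^s}\le\|\omega_0\|_{L^s}$ for all $t\geq0$ and $1\le s<p$.
\end{theorem}

Thus the set of data with a unique solution is nowhere dense, and even porous. The two extreme cases read as follows.

\begin{coro}[$\alpha$-SQG in the Yudovich class]\label{cor:sqg}
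Let $0<\alpha\leq\kappa_0$. Every datum in an open and dense subset of $L^1\cap L^\infty(\RR^2)$ generates a continuum of bounded weak solutions of the unforced $\alpha$-SQG equation.
\end{coro}

\begin{coro}[2D Euler]\label{cor:euler}
Let $2/\kappa_0\le p<\infty$. Every vorticity in an open and dense subset of $L^1\cap L^{p,\infty}(\RR^2)$ generates a continuum of weak solutions of the unforced Euler equation.
\end{coro}

For $\alpha>0$ we do not know of an earlier published example of even one bounded datum with two bounded solutions and no force. For $\alpha=0$ the existence of such examples with unbounded vorticity is due to the works quoted above. What is new in that case is that they fill an open and dense set.

We now describe the proof. At a Lebesgue point of a given datum we add concentric copies of an unstable vortex ring, with radii $l_n=l_0\rho^n$ and growth rates $\lambda_n\sim l_n^{-\kappa}$. A disturbance of ring $n$ grows, saturates, and excites ring $n-1$. Since $\sum\lambda_n^{-1}<\infty$, a disturbance from arbitrarily small scales reaches a fixed scale in a bounded time. The picture goes back to Lorenz \cite{Lor}, and a cascade through nested unstable rings is the mechanism of Coiculescu's construction \cite{Co1,Co2}, which is the closest earlier work. An open set of data has no symmetry and contains no reference steady state to compare with. Three ingredients deal with this.
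\begin{itemize}
\item \textit{Near resonance.} We take $\lambda_{n+1}/\lambda_n=1+\delta$ with $\delta$ small. The signal that a ring sends during its linear phase is then received with a gain of order $\delta^{-1}$, and it dominates whatever the ring emits after saturation. The saturated rings are controlled only through their mass, their impulse and the size of their support.
\item \textit{A bounded number of turnover times.} Each ring has to be followed only for a time $O(\lambda_n^{-1})$. The construction therefore tolerates errors of a fixed relative size at every scale. In a suitable moving frame, both the original datum and a small perturbation in $\XX$ produce errors of this kind.
\item \textit{A winding number.} We seed ring $N$ with an arbitrary phase. The phase of a larger ring cannot be predicted, but as a function of the seed it has degree one. Hence the approximate solutions cannot all have the same limit as $N\to\infty$.
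\end{itemize}
The unstable ring is a modification of the classical shielded vortex \cite{Fli}. As in \cite{CFMS}, we obtain it by smoothing a piecewise constant profile.

\begin{remark}[Relation to generic uniqueness]
The results on generic uniqueness start from a dense set of regular data. Smooth functions are not dense in $\XX$, so there is no conflict with Theorem \ref{thm:main}.
\end{remark}

\begin{remark}[What is not proved]
The constant $\kappa_0$ is small and we have not computed it. The restriction comes from near resonance, which requires $\rho^{-\kappa}=1+\delta$ with $\rho$ small. In particular the SQG equation $\alpha=1$ is not covered. The argument also needs $\kappa>0$, and it says nothing about logarithmic symbols that violate the Osgood condition.
\end{remark}

Section \ref{sec:pre} collects the estimates for the velocity and the properties of the unstable ring. Section \ref{sec:approx} defines the data and the approximate solutions. Section \ref{sec:ring} treats a single ring, and Section \ref{sec:cascade} one step of the cascade. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The ring is constructed in Appendix \ref{sec:app}.

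\medskip
\noindent\textbf{Notations.} We identify $\RR^2$ with $\mathbb C$, use polar coordinates $(r,\vartheta)$, and write $B_r=B(0,r)$. The pairing $\langle f,g\rangle=\int fg$ is bilinear, and
\[
Q(f)\triangleq\int_{\RR^2}\bar y^{\,2}f(y)\,\dd y .
\]
A vector field is \emph{azimuthal} if it has the form $A(|y|)y^\perp$. We write $\uE[f]=K_0*f$ for the Euler velocity. We always assume $0<\kappa\le\frac18$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$, and those denoted by $C$, depend only on the ring $\Theta$ of Lemma \ref{lem:ring}. Any other dependence is shown by a subscript.

\section{Preliminaries}\label{sec:pre}

\begin{definition}\label{def:weak}
A global weak solution with datum $\omega_0\in\XX$ is a function $\omega\in L^\infty([0,\infty);\XX)$, weakly continuous in time with values in $L^2$, such that for all $\chi\in C_c^1(\RR^2\times[0,\infty))$,
\[
\int_0^\infty\!\!\int_{\RR^2}\omega\,(\partial_t\chi+u[\omega]\cdot\nabla\chi)\,\dd x\,\dd t+\int_{\RR^2}\omega_0\,\chi(\cdot,0)\,\dd x=0 .
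\]
\end{definition}

\subsection{Estimates for the velocity}
Summing over dyadic annuli gives, for $r>0$,
\begin{equation}\label{eq:dyadic}
\int_{|x-y|<r}\frac{|f(y)|\,\dd y}{|x-y|^{1+\alpha}}\le Cr^{1-\kappa}|f|_p,\qquad
\int_{|x-y|>r}\frac{|f(y)|\,\dd y}{|x-y|^{2+\alpha}}\le C_\kappa r^{-\kappa}|f|_p .
\end{equation}
The usual splitting of the kernel then yields
\begin{equation}\label{eq:holder}
\|u[f]\|_{L^\infty}\lesssim\|f\|_{\XX},\qquad |u[f](x)-u[f](x')|\le C_\kappa|f|_p|x-x'|^{1-\kappa},
\end{equation}
and
\begin{equation}\label{eq:sup}
\|u[f]\|_{L^\infty}\lesssim\|f\|_{L^\infty}^{\frac{1+\alpha}2}\|f\|_{L^1}^{\frac{1-\alpha}2}.
\end{equation}
We treat $K_\alpha$ as a perturbation of $K_0$ by means of the elementary bound
\begin{equation}\label{eq:Kdiff}
\|K_\alpha-K_0\|_{L^1(B_4)}+\|K_\alpha-K_0\|_{C^3(\{r\le|x|\le4\})}\le C_r\,\alpha .
\end{equation}

\subsection{The unstable ring}
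For a smooth radial function $\Theta$ supported in $B_1$, write $\uE[\Theta]=\Omega(|y|)y^\perp$. The linearized Euler operator on $L^2(B_2)$ is
\[
Lw=-\Omega\,\partial_\vartheta w-\uE[w]\cdot\nabla\Theta .
\]
Its first term is skew-adjoint and its second term is compact. We denote by $L^T$ its transpose with respect to $\langle\cdot,\cdot\rangle$. A \emph{mode} is a function in $C^\infty(\overline{B_2})$ of the form $f(r)e^{i\ell\vartheta}$.

\begin{lemma}\label{lem:ring}
There are $r_0\in(0,1)$, a radial function $\Theta\in C_c^\infty(\{r_0<|y|<1\})$ with $\int\Theta=0$, numbers $\mu\in\mathbb C$ and $\mu_1\in(0,1)$ with $\operatorname{Re}\mu=1$, and modes $E=E(r)e^{2i\vartheta}$ and $\phi_*=\phi_*(r)e^{-2i\vartheta}$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $LE=\mu E$, $L^T\phi_*=\mu\phi_*$, $\langle E,\phi_*\rangle=1$, and $E$ is supported in $\{r_0<|y|<1\}$.
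\item $Q(E)\ne0$. Moreover there is $c_1\neq0$ such that $-\langle\uE[g]\cdot\nabla\Theta,\phi_*\rangle=c_1Q(g)$ for all $g\in L^1$ supported in $B_{r_0}$.
\item For every mode $\phi$, the function $\phi^\perp\triangleq\phi-\langle E,\phi\rangle\phi_*-\langle\bar E,\phi\rangle\bar\phi_*$ satisfies
\[
\|e^{sL^T}\phi^\perp\|_{C^1(\overline{B_2})}\le C_\phi\,e^{\mu_1s},\qquad s\geq0 .
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{sec:app}. We fix $\Theta$ from now on, as well as a number $\mu'$ with $\max\{\mu_1,\frac12\}<\mu'<1$. Since $\uE[\Theta]=0$ on $B_{r_0}$, \eqref{eq:Kdiff} gives
\begin{equation}\label{eq:hole}
\|u[\Theta]\|_{C^3(B_{r_0/4})}\lesssim\alpha .
\end{equation}

\section{The data and the approximate solutions}\label{sec:approx}

\subsection{Construction}
Let $\delta\in(0,1)$ and $A\ge1$ be absolute constants, and let $\ee\in(0,1)$ be a number that depends only on $\alpha$ and $p$. They are fixed in Section \ref{sec:cascade}. Put
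\[
q=1+\delta,\quad\rho=q^{-1/\kappa},\quad\eta=\rho^4,\quad\sigma=\rho^{-2/p}\in[1,2],\quad
\sm=\frac\kappa\delta+\rho,\quad T_*=\frac q\delta\log\frac1\eta .
\]
We take $\kappa$ so small that $\rho\le r_0/100$ and $A\eta\le1$.

Let $\omega^\flat\in\XX$ be arbitrary, and let $x_0$ be a Lebesgue point of $\omega^\flat$. For $a>0$ and $l_0\in(0,1]$ define
\[
l_n=l_0\rho^n,\qquad a_n=a\,l_n^{-2/p},\qquad\lambda_n=a_nl_n^{-\alpha}=a\,l_n^{-\kappa}=\lambda_0q^n .
\]
We consider the data
\begin{equation}\label{eq:data}
\omega^{\mathrm{in}}=\omega^\flat+\sum_{n\ge0}a_n\Theta\Big(\frac{x-x_0}{l_n}\Big)+h,\qquad h\in\XX .
\end{equation}
The terms of the sum have disjoint supports. The sum is bounded by $Ca|x-x_0|^{-2/p}$, so its norm in $\XX$ is at most $Ca$.

For $N\in\mathbb N$ and $\zeta\in\mathbb C$ with $|\zeta|=1$, we modify \eqref{eq:data} by deleting the terms with $n>N$, and by replacing $\Theta$ in the term $n=N$ with $\Theta+2\operatorname{Re}(A\eta\zeta E)$. Let $\omega=\omega^{N,\zeta}$ be the solution, with this modified datum, of
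\[
\partial_t\omega+u^\nu[\omega]\cdot\nabla\omega=0,\qquad u^\nu=j_\nu*u .
\]
Here $j_\nu$ is a standard radial mollifier supported in $B_\nu$, and $\nu=\nu_N\le1/N$ is chosen below. The kernel $j_\nu*K_\alpha$ is smooth with bounded derivatives. Hence this problem has a unique global solution, transported by a smooth area-preserving flow that depends continuously on $\zeta$.

Transporting each part of the datum by this flow, we write
\[
\omega=\omega_*+\sum_{n=0}^N\omega_{(n)},\qquad\omega_*|_{t=0}=\omega^\flat+h .
\]
We call $\omega_{(n)}$ \emph{ring $n$}, and write $\omega_{<n}$ and $\omega_{\ge n}$ for the partial sums of the rings. By \eqref{eq:sup},
\begin{equation}\label{eq:innerspeed}
\|u[\omega_{\geq n}]\|_{L^\infty}\lesssim\sum_{j\ge n}\lambda_jl_j\lesssim\lambda_nl_n .
\end{equation}
For $0\le n\le N+1$ we define the center $z_n(t)$ by
\[
\dot z_n=u^\nu[\omega_*+\omega_{<n}](z_n),\qquad z_n(0)=x_0 .
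\]

\subsection{The background is negligible}
Let $\bar c=\omega^\flat(x_0)$ if $p=\infty$, and $\bar c=0$ if $p<\infty$.

\begin{lemma}\label{lem:back}
There is $c_*=c_*(\alpha,p)\in(0,1]$ with the following property. Given $\omega^\flat$, $x_0$ and $a$, one can choose $l_0$ and the numbers $\nu_N$ so that, whenever $|h|_p\le c_*a$, $|\zeta|=1$, $0\le n\le N+1$ and $\lambda_nt\le2T_*$,
\begin{gather}
|u[\omega_*](x)-u[\omega_*](z_n)|\le\tfrac12\ee\lambda_nl_n\quad\text{for }|x-z_n|\le l_n/\rho,\label{eq:back1}\\
\int_{B(z_n,l_n/\rho)}|\omega_*-\bar c|\,\dd x\le\ee\,a_nl_n^2,\label{eq:back2}\\
\|(u^\nu-u)[\omega_*+\omega_{<j}]\|_{L^\infty}\le\tfrac14\ee\lambda_nl_n\quad\text{for }0\le j\le N+1 .\label{eq:back3}
\end{gather}
\end{lemma}

\begin{proof}
The norm $|\cdot|_p$ is preserved by the flow. So all the functions $\omega_*+\omega_{<j}$ have norm at most $M\triangleq|\omega^\flat|_p+Ca$. By \eqref{eq:holder}, the left side of \eqref{eq:back3} is at most $C_\kappa M\nu^{1-\kappa}$. This gives \eqref{eq:back3} for small $\nu_N$.

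Write $\omega_*=\omega'+\omega''$, where $\omega'$ and $\omega''$ are the transports of $\omega^\flat$ and $h$. The contribution of $\omega''$ to \eqref{eq:back1} is at most $C_\kappa c_*\rho^{-1}\lambda_nl_n$, by \eqref{eq:holder}. Its contribution to \eqref{eq:back2} is at most $Cc_*\rho^{-2}a_nl_n^2$. We choose $c_*$ so that both are less than half of the required bounds.

For $\omega'$, put $F(y)=a_n^{-1}(\omega'(z_n+l_ny,t)-\bar c)$, so that $|F|_p\le2M/a$. If $x(t)$ is a particle trajectory and $y=(x-z_n)/l_n$, then \eqref{eq:holder} and \eqref{eq:innerspeed} give
\[
|\dot y|\le\lambda_n\big(C_\kappa(M/a)|y|^{1-\kappa}+C\big).
\]
Hence for every $R'$ there is $R''$, depending only on $R'$, $M/a$, $\kappa$ and $T_*$, such that the particles in $B(z_n(t),R'l_n)$ started in $B(x_0,R''l_n)$. Therefore
\[
\|F\|_{L^1(B_{R'})}\le a_n^{-1}l_n^{-2}\int_{B(x_0,R''l_n)}|\omega^\flat-\bar c|\,\dd x .
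\]
Since $x_0$ is a Lebesgue point, the right side tends to $0$ as $l_0\to0$, uniformly in $n$. For $p<\infty$ we also use here that $a_n\to\infty$. This proves \eqref{eq:back2}.

Next,
\[
\frac{u[\omega'](z_n+l_ny)-u[\omega'](z_n)}{\lambda_nl_n}=\int_{\RR^2}\big(K_\alpha(y-w)-K_\alpha(-w)\big)F(w)\,\dd w .
\]
Indeed, if $\bar c\ne0$ then $\alpha>0$, and the difference of the kernels is integrable with integral zero. For $|y|\le\rho^{-1}$, $R'\geq2\rho^{-1}$ and $r\in(0,1)$, \eqref{eq:dyadic} bounds the right side by
\[
C_\kappa\frac Ma\big(\rho^{-1}(R')^{-\kappa}+r^{1-\kappa}\big)+Cr^{-1-\alpha}\|F\|_{L^1(B_{R'})}.
\]
We take $R'$ large, then $r$ small, and then $l_0$ small. This proves \eqref{eq:back1}.
\end{proof}

From now on $l_0$, $\nu_N$ and $h$ are as in Lemma \ref{lem:back}.

\subsection{Rescaled variables}
We describe ring $n$ in the variable $y=(x-z_n)/l_n$, and define
\[
\Theta+W_n=a_n^{-1}\omega_{(n)},\qquad f_n=a_n^{-1}\omega_{\geq n},\qquad d_n=\frac{z_{n+1}-z_n}{l_n}.
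\]
Then $f_{N+1}=0$ and
\[
f_n=\Theta+W_n+g_n,\qquad g_n(y)=\sigma f_{n+1}\Big(\frac{y-d_n}\rho\Big).
\]
The unperturbed radial versions of these functions are given by $f^\circ_{N+1}=0$, $g^\circ_n=\sigma f^\circ_{n+1}(\cdot/\rho)$ and $f_n^\circ=\Theta+g_n^\circ$. Note that
\[
\int f_n=\int f^\circ_n=0,\qquad\|f_n\|_{L^1}+\|f^\circ_n\|_{L^1}+\|W_n\|_{L^\infty}+\|u[f_n]\|_{L^\infty}\lesssim1 .
\]
In the time variable $s=\lambda_nt$, both $\Theta+W_n$ and $f_n$ are transported by the divergence-free field
\begin{equation}\label{eq:U}
U_n=u[f_n]+v_n+e_n,\qquad v_n(y)=\frac{u[\omega_{<n}](z_n+l_ny)-u[\omega_{<n}](z_n)}{\lambda_nl_n}.
\end{equation}
By \eqref{eq:back1} and \eqref{eq:back3}, the remainder satisfies $|e_n|\le\ee$ for $|y|\le\rho^{-1}$ and $s\le2T_*$.

The amplitude of the unstable mode is $b_n=\langle W_n,\phi_*\rangle$, and the impulse is $P_n=\int yf_n\,\dd y$. We measure the perturbation of ring $n$ by
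\[
X_n=\|W_n\|_{L^2},\qquad Z_n=X_n+|d_n|+\rho^{-1}|P_n| .
\]
We measure the influence of the smaller and of the larger rings by
\[
I_n=\sup_{\|\phi\|_{C^3(B_{r_0/4})}\le1}|\langle g_n-g_n^\circ,\phi\rangle|,\qquad Y_n=\sum_{j=1}^nq^{-j}Z_{n-j},
\]
and we put $H_n=I_n+Y_n+\ee/\rho$. These quantities are used only under condition $(\mathbf G_m)$ below, which places the supports in the relevant balls.

\section{Estimates for a single ring}\label{sec:ring}

Throughout this section $0\le m\le N$, we assume $\lambda_mt\le T_*$, and we assume that the rings are in the following position.
\begin{enumerate}[label=$(\mathbf G_m)$]
\item For all $n\le m$, $\operatorname{supp}(\Theta+W_n)\subset\mathcal A\triangleq\{\frac{r_0}2\le|y|\le\frac32\}$ and $|d_n|\le\frac{r_0}{16}$. Moreover $\operatorname{supp}f_{m+1}\subset B_{r_0/(8\rho)}$.
\end{enumerate}
Then $\operatorname{supp}g_n\subset B_{r_0/4}$ and $\operatorname{supp}f_n\subset B_2$ for $n\le m$. Nothing is assumed about the structure of $f_{m+1}$, which we call the \emph{core}.

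\subsection{Interaction between the rings}

\begin{lemma}\label{lem:outer}
Let $n\le m+1$. On $B_{r_0/(8\rho)}$ we have $v_n=v_n^\circ+\tilde v_n$, where $v^\circ_n$ is azimuthal and independent of $t$ and $\zeta$, $\tilde v_n(0)=0$, and
\[
|\nabla v_n^\circ|\lesssim\sm,\qquad|\nabla^2v_n^\circ|+|\nabla^3v^\circ_n|\lesssim\alpha\rho,\qquad|\nabla\tilde v_n|\lesssim Y_n,\qquad|\nabla^2\tilde v_n|\lesssim\rho Y_n .
\]
\end{lemma}

\begin{proof}
Ring $n-j$ contributes to $v_n$ the field $(q\rho)^{-j}u[\Theta+W_{n-j}](D_j+\rho^jy)$, minus its value at $y=0$. Here $D_j=\sum_{i=0}^{j-1}\rho^id_{n-j+i}$. The points $D_j+\rho^jy$ lie in $B_{r_0/4}$, away from $\mathcal A$. Set
\[
v_n^\circ(y)=\sum_{j=1}^n(q\rho)^{-j}u[\Theta](\rho^jy).
\]
The bounds for $v^\circ_n$ follow from \eqref{eq:hole} and $\sum q^{-j}\le\delta^{-1}$. For $k=1,2$,
\[
|\nabla^k\tilde v_n|\lesssim\sum_jq^{-j}\rho^{(k-1)j}(X_{n-j}+|D_j|),
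\]
and $\sum_jq^{-j}|D_j|\lesssim\sum_jq^{-j}|d_{n-j}|$.
\end{proof}

We define $\Omega_n\in\RR$ by $\nabla v^\circ_n(0)y=\Omega_ny^\perp$, and set $\mu_{(n)}=\mu-2i\Omega_n$. Thus $\operatorname{Re}\mu_{(n)}=1$ and $\mu_{(n)}=\mu+O(\sm)$.

\begin{lemma}\label{lem:inner}
For $n<m$ we have
\begin{gather}
I_n\lesssim\eta\,(Z_{n+1}+I_{n+1}+Z_n),\label{eq:In}\\
|Q(g_n)-\sigma\eta\,Q(f_{n+1})|\lesssim\eta\,Z_nZ_{n+1}.\label{eq:Qg}
\end{gather}
If the core is supported in $B_\varrho$ with $1\le\varrho\le r_0/(8\rho)$, then
\begin{equation}\label{eq:Im}
I_m\lesssim\eta\,(\rho^{-1}|P_{m+1}|+\varrho^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\phi\|_{C^3(B_{r_0/4})}\le1$. A change of variables gives
\[
\langle g_n-g^\circ_n,\phi\rangle=\sigma\rho^2\langle f_{n+1}-f^\circ_{n+1},\phi(d_n+\rho\,\cdot)\rangle+\sigma\rho^2\langle f^\circ_{n+1},\phi(d_n+\rho\,\cdot)-\phi(\rho\,\cdot)\rangle .
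\]
The function $f^\circ_{n+1}$ annihilates affine functions, so the last term is $O(\eta|d_n|)$. In the first term write
\[
\phi(d_n+\rho y)=\phi(d_n)+\rho\nabla\phi(d_n)\cdot y+\rho^2\psi(y).
\]
The affine part contributes $O(\rho^3|P_{n+1}|)$. For $n<m$ we have $\|\psi\|_{C^3(B_2)}\lesssim1$ and $f_{n+1}-f^\circ_{n+1}=W_{n+1}+g_{n+1}-g^\circ_{n+1}$, which gives \eqref{eq:In}. For $n=m$ we use $|\psi(y)|\lesssim|y|^2$, which gives \eqref{eq:Im}. Finally \eqref{eq:Qg} follows from the identity $Q(g_n)=\sigma\eta Q(f_{n+1})+2\sigma\rho^3\bar d_n\bar P_{n+1}$.
\end{proof}

\subsection{Evolution of one ring}
For a function $F\geq0$ on an interval $[0,s_1]$, let
\[
F^\sharp(s)\triangleq\sup_{0\le s'\le s}e^{\mu'(s-s')}F(s').
\]
Then $F\le F^\sharp=(F^\sharp)^\sharp$. We have $F^\sharp=F$ when $e^{-\mu's}F$ is nondecreasing. Also $\int_0^se^{\mu''(s-s')}F\,\dd s'\le(\mu'-\mu'')^{-1}F^\sharp(s)$ for $\mu''<\mu'$.

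In the next lemma we drop the index $n$, except in $\mu_{(n)}$. A prime denotes $\dd/\dd s$ with $s=\lambda_nt$, and the origin of $s$ is moved to the beginning of the interval considered.

\begin{lemma}\label{lem:one}
There is $\varepsilon_*>0$ with the following property. Let $n\le m$, and suppose that $(\mathbf G_m)$ and $X+I+Y+\sm\le\varepsilon_*$ hold on an interval $[0,s_1]$. Then on that interval
\begin{align}
|Z'|&\lesssim Z+H,\label{eq:crude}\\
|b'-\mu_{(n)}b-c_1Q(g)|&\lesssim(X+\alpha)(X+I)+\rho X+Y+\ee,\label{eq:b}\\
Z&\lesssim e^{\mu's}Z(0)+(|b|+H)^\sharp,\label{eq:Z}\\
|Q(f)-Q(E)\,b|&\lesssim e^{\mu's}X(0)+\big(H+X(X+\sm)\big)^\sharp .\label{eq:Q}
\end{align}
Moreover, the radial component of $U$ on $\mathcal A$ is $O(X^{1/2}+H)$.
\end{lemma}

\begin{proof}
Decompose $U=\uE[\Theta]+\uE[W]+V^\circ+\tilde V$, where
\[
V^\circ=(u-\uE)[\Theta]+u[g^\circ]+v^\circ,\qquad\tilde V=(u-\uE)[W]+u[g-g^\circ]+\tilde v+e .
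\]
The field $V^\circ$ is azimuthal. By \eqref{eq:Kdiff} and Lemma \ref{lem:outer},
\[
\|V^\circ-\Omega_ny^\perp\|_{L^\infty(\mathcal A)}\lesssim\alpha+\rho,\qquad\|\tilde V\|_{L^2(\mathcal A)}\lesssim\alpha X+I+Y+\ee .
\]
The radial component of $U$ is that of $u[W]+u[g-g^\circ]+\tilde v+e$. On $\mathcal A$ we have $|u[W]|\lesssim\|W\|_{L^4}\lesssim X^{1/2}$, which proves the last assertion.

Since $V^\circ\cdot\nabla\Theta=0$, the equation for $W$ is
\begin{equation}\label{eq:W}
W'=LW-\tilde V\cdot\nabla\Theta-(\uE[W]+V^\circ+\tilde V)\cdot\nabla W .
\end{equation}

\textit{The unstable mode.} We pair \eqref{eq:W} with $\phi_*$ and integrate by parts in the last term. The rigid rotation contributes $\Omega_n\langle W,\partial_\vartheta\phi_*\rangle=-2i\Omega_nb$. By Lemma \ref{lem:ring}(ii), \eqref{eq:Kdiff} and $Q(g^\circ)=0$,
\[
-\langle u[g-g^\circ]\cdot\nabla\Theta,\phi_*\rangle=c_1Q(g)+O(\alpha I).
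\]
All the other terms are bounded by the right side of \eqref{eq:b}.

\textit{Other modes.} Let $\phi$ be a mode. We pair \eqref{eq:W} at time $s'$ with $e^{(s-s')L^T}\phi^\perp$, integrate in $s'$, and use Lemma \ref{lem:ring}(iii). Since $W$ is real and $\alpha\le\sm$, this gives
\begin{equation}\label{eq:duhamel}
\big|\langle W,\phi\rangle-\langle E,\phi\rangle b-\langle\bar E,\phi\rangle\bar b\,\big|\le C_\phi\Big(e^{\mu's}X(0)+\big(H+X(X+\sm)\big)^\sharp\Big).
\end{equation}
Taking $\phi=\bar y^2$ and using $Q(f)=Q(W)+O(I)$, we obtain \eqref{eq:Q}.

\textit{The $L^2$ norm.} The transport terms in \eqref{eq:W} do not change $X$. Hence
\[
(X^2)'=2\langle SW,W\rangle+O\big(X(\alpha X+H)\big),
\]
where $S$ is the symmetric part of the compact operator $w\mapsto-\uE[w]\cdot\nabla\Theta$. The span of the modes is dense in $L^2(B_2)$. So there are finitely many modes $\phi_i$ such that $\langle Sw,w\rangle\le\frac18\|w\|_{L^2}^2+C\sum_i|\langle w,\phi_i\rangle|^2$ for all real $w$. For small $\varepsilon_*$ it follows that
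\[
(X^2)'\le\tfrac12X^2+C\sum_i|\langle W,\phi_i\rangle|^2+CH^2 .
\]
By Gr\"onwall's inequality and \eqref{eq:duhamel},
\[
X^\sharp\lesssim e^{\mu's}X(0)+(|b|+H)^\sharp+\varepsilon_*X^\sharp .
\]
We absorb the last term on the left. We also have $|X'|\lesssim X+H$.

\textit{The offset and the impulse.} By the definition of the centers and Lemma \ref{lem:back},
\[
d'=u[\Theta+W](d)+v(d)+O(\ee),\qquad\text{so}\qquad|d'|\lesssim(\sm+Y)|d|+X+\ee .
\]
Since $K_\alpha$ is odd, $\int u[f]f=0$, and therefore
\begin{equation}\label{eq:P}
P'=\int(v+e)f\,\dd y .
\end{equation}
We have $\int v^\circ f^\circ=0$ by parity. We subtract from $v^\circ$ and $\tilde v$ their linear parts at the origin and use Lemma \ref{lem:outer}. This gives
\[
\Big|\int v^\circ(f-f^\circ)\Big|\lesssim\sm|P|+\alpha\rho(X+I),\qquad\Big|\int\tilde vf\Big|\lesssim Y|P|+\rho Y .
\]
Thus $\rho^{-1}|P'|\lesssim(\sm+Y)\rho^{-1}|P|+X+H$. These inequalities prove \eqref{eq:crude}. Together with the bound for $X^\sharp$ and Gr\"onwall's inequality, they prove \eqref{eq:Z} when $\varepsilon_*$ is small.
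\end{proof}

\section{One step of the cascade}\label{sec:cascade}

We use absolute constants $C_0,C_1,A,\varepsilon,\delta,R$, chosen in this order. Here $\varepsilon$ and $\delta$ are small and the others are large. After that, $\kappa_0$ is chosen small. We write $o(1)$ for a quantity that tends to $0$ as $\kappa\to0$ with these six constants fixed, uniformly in all the other variables. For instance $\rho$, $\sm$ and $\rho T_*$ are $o(1)$. We also note that
\begin{equation}\label{eq:alphaT}
\alpha\log(1/\eta)\le4\kappa\log(1/\rho)=4\log q\le4\delta .
\end{equation}
Fix an integer $J\ge2$ with $q^{-J}T_*\le\eta^3$, and set
\[
\ee=\eta^2(R\eta)^J,\qquad\ee_1=\rho^{-1}(R\eta)^J .
\]
Conditions involving a ring with a negative index are understood to be void.

\begin{definition}\label{def:S}
The solution is in \emph{state $(\mathbf S_m)$} at time $t$ if $\lambda_mt\le T_*/q$ and, with $\beta=|b_m(t)|$,
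\begin{enumerate}[label=(\alph*)]
\item $A\eta\le\beta\le R\eta$ and $Z_m\le C_0\beta$;
\item $Z_{m-j}\le R(R\eta)^j\beta$ for $1\le j<J$;
\item $Z_n\le\ee_1\lambda_nt$ for $n\le m-J$;
\item $\operatorname{supp}(\Theta+W_n)\subset\{r_0-\rho\lambda_nt\le|y|\le1+\rho\lambda_nt\}$ for $n\le m$;
\item $\operatorname{supp}f_{m+1}\subset B_2$ and $|P_{m+1}|\le\rho$.
\end{enumerate}
\end{definition}

At $t=0$ we have $b_N=A\eta\zeta$, all $d_n$ and $P_n$ vanish, and $W_n=0$ for $n<N$. So the solution is in state $(\mathbf S_N)$ at $t_N=0$, provided that $C_0\ge2\|E\|_{L^2}$ and $R\geq A$.

\begin{proposition}\label{prop:step}
The constants can be chosen so that the following holds for $\kappa\le\kappa_0$. Suppose that the solution is in state $(\mathbf S_m)$ at time $t_m$. Let
\[
\beta=|b_m(t_m)|,\qquad T=\log(\varepsilon/\beta),\qquad t_{m-1}=t_m+T/\lambda_m .
\]
Then $\lambda_mt_{m-1}\le T_*$. On $[t_m,t_{m-1}]$ we have $(\mathbf G_m)$, and $Y_n\le\rho$ for $n\le m$. At time $t_{m-1}$ we have $|P_m|\le\rho$ and
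\begin{equation}\label{eq:out}
\big|Q(f_m)-Q(E)e^{\mu_{(m)}T}b_m(t_m)\big|\le\tfrac12|Q(E)|\varepsilon .
\end{equation}
If $m\geq1$, then the solution is in state $(\mathbf S_{m-1})$ at time $t_{m-1}$, and
\begin{equation}\label{eq:transfer}
\big|b_{m-1}(t_{m-1})-\gamma_me^{\mu_{(m)}T}b_m(t_m)\big|\le\tfrac12|\gamma_m|\varepsilon,
\end{equation}
where $\gamma_m\neq0$ does not depend on $\zeta$.
\end{proposition}

\begin{proof}
By (a) we have $\log(\varepsilon/(R\eta))\le T\le\log(1/\eta)$. Hence $T\to\infty$ as $\kappa\to0$, and $\lambda_mt_{m-1}\le T_*/q+\log(1/\eta)=T_*$.

We use the time $\tau=\lambda_m(t-t_m)\in[0,T]$, so that $\beta e^\tau\le\varepsilon$. For $n\le m$ the time of ring $n$ runs no faster than $\tau$. Therefore \eqref{eq:Z} and \eqref{eq:Q} remain true with $\tau$ in place of $s$. Define the barriers
\[
\mathcal B_j(\tau)=\tfrac12(R\eta)^j\beta e^\tau\big(1+R^2e^{-\delta\tau/4}\big)\le R^2(R\eta)^j\beta e^\tau .
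\]
We require $\delta\le(1-\mu')/2$. Then $\mathcal B_j^\sharp=\mathcal B_j$. Since $1/q\le1-\delta/2$, we also have
\begin{equation}\label{eq:barrier}
e^{\tau/q}\mathcal B_j(0)\le\mathcal B_j(\tau),\qquad\int_0^\tau e^{(\tau-\tau')/q}\mathcal B_j(\tau')\,\dd\tau'\le\frac4\delta\mathcal B_j(\tau).
\end{equation}

We argue by continuity. Assume that on $[0,T']\subset[0,T]$ we have $(\mathbf G_m)$ and
\begin{equation}\label{eq:boot}
Z_m\le C_1\beta e^\tau,\qquad Z_{m-j}\le\mathcal B_j\ \ (1\le j<J),\qquad Z_n\le2\ee_1\eta^3\ \ (n\le m-J).
\end{equation}
At $\tau=0$ these conditions hold with room to spare, because $\lambda_nt\le q^{-J}T_*\le\eta^3$ for $n\le m-J$. We improve all of them in Steps 1--5. Since $\beta\geq\eta$, we have $2\ee_1\eta^3\le\mathcal B_J$. Thus $Z_{m-j}\le\mathcal B_j$ also for $j=J$.

\medskip\noindent\textbf{Step 1: the larger rings.}
Summing \eqref{eq:boot}, and using $\beta\ge\eta$ and $R^3\eta=o(1)\rho^2$, we find
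\begin{equation}\label{eq:Y}
Y_{m-j}+\ee/\rho\le\rho^2(R\eta)^j\beta e^\tau\ \ (0\le j<J),\qquad Y_n\lesssim\delta^{-1}\ee_1\eta^3\ \ (n\le m-J).
\end{equation}
In particular $Y_n\le\rho$ for $n\le m$, and $Y_{m+1}\le Z_m+Y_m\le C_1\varepsilon+o(1)$.

\medskip\noindent\textbf{Step 2: the core and the smaller rings.}
Let $\varrho(\tau)\geq2$ be the radius of the smallest ball, centered at $0$ and of radius at least $2$, that contains the support of the core. By \eqref{eq:U} and Lemma \ref{lem:outer}, the particles of the core have speed at most $C+C(\sm+Y_{m+1})|y|$. By \eqref{eq:P}, which also holds for the core,
\[
\Big|\frac{\dd P_{m+1}}{\dd\tau}\Big|\lesssim(\sm+Y_{m+1})|P_{m+1}|+\rho\varrho^2+\ee .
\]
We choose $\varepsilon$ so that $C_1\varepsilon$ is small. Then (e) and Gr\"onwall's inequality give
\[
\varrho\lesssim e^{\tau/16}\le\rho^{-1/4},\qquad\rho^{-1}|P_{m+1}|\lesssim e^{\tau/8}.
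\]
This improves the condition on the core in $(\mathbf G_m)$. By \eqref{eq:Im},
\begin{equation}\label{eq:I0}
I_m\lesssim\eta e^{\tau/8}\le\beta e^\tau,\qquad\sup_{[0,T']}I_m+\int_0^{T'}I_m\,\dd\tau=o(1).
\end{equation}
We now apply \eqref{eq:In} by induction on $j$. If $R$ is large compared with $C_1$, we obtain
\begin{equation}\label{eq:Ij}
\begin{gathered}
I_{m-1}\lesssim C_1\eta\beta e^\tau,\qquad I_{m-j}\le\frac{CC_1}R\mathcal B_j\le\mathcal B_j\ \ (1\le j\le J),\\
I_n\le R^2(R\eta)^J\ \ (n\le m-J).
\end{gathered}
\end{equation}
It follows that Lemma \ref{lem:one} applies to every $n\le m$.

\medskip\noindent\textbf{Step 3: ring $m$.}
By \eqref{eq:b}, \eqref{eq:Y}, \eqref{eq:I0} and $|Q(g_m)|\lesssim I_m$,
\[
\Big|\frac{\dd}{\dd\tau}\big(e^{-\mu_{(m)}\tau}b_m\big)\Big|\lesssim\eta e^{-7\tau/8}+C_1^2\beta^2e^\tau+C_1(\alpha+\rho)\beta .
\]
We integrate, using $\eta\le\beta/A$ and \eqref{eq:alphaT}. This gives
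\[
\big|b_m-e^{\mu_{(m)}\tau}b_m(t_m)\big|\lesssim\big(A^{-1}+C_1^2\varepsilon+C_1\delta+o(1)\big)\beta e^\tau .
\]
By \eqref{eq:Q},
\[
|Q(f_m)-Q(E)b_m|\lesssim C_0\beta e^{\mu'\tau}+\big(C_1^2\varepsilon+o(1)\big)\beta e^\tau .
\]
We take $A$ large, and $C_1^2\varepsilon$ and $C_1\delta$ small. Then $|b_m|\le2\beta e^\tau$ and
\begin{equation}\label{eq:signal}
Q(f_m)=Q(E)\big(e^{\mu_{(m)}\tau}b_m(t_m)+r_1\big),\qquad|r_1|\le\frac{\beta e^\tau}{5|\mu|}+CC_0\beta e^{\mu'\tau}.
\end{equation}
Now \eqref{eq:Z} gives $Z_m\le CC_0\beta e^\tau$. We fix $C_1=2CC_0$ with this constant $C$. This improves the first bound in \eqref{eq:boot}.

\medskip\noindent\textbf{Step 4: the rings $n<m$.}
Let $1\le j<J$. The growth rate of $b_{m-j}$ in the time $\tau$ is $q^{-j}\le1/q$. By \eqref{eq:Y} and \eqref{eq:Ij}, the other terms in \eqref{eq:b} are $O(C_1R^{-1}\mathcal B_j)$. By (b), $Z_{m-j}(t_m)\le2R^{-1}\mathcal B_j(0)$. So \eqref{eq:barrier}, followed by \eqref{eq:Z}, gives
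\[
|b_{m-j}|\lesssim\frac{C_1}{R\delta}\mathcal B_j,\qquad Z_{m-j}\lesssim\frac{C_1}{R\delta}\mathcal B_j .
\]
For $R$ large compared with $C_1/\delta$, this improves the second bound in \eqref{eq:boot}.

For $n\le m-J$ we have $Z_n+H_n=o(1)\ee_1$, by \eqref{eq:boot}, \eqref{eq:Y} and \eqref{eq:Ij}. Then \eqref{eq:crude} and (c) give
\begin{equation}\label{eq:frozen}
Z_n\le\ee_1\lambda_nt\le\ee_1\eta^3 .
\end{equation}
This improves the third bound in \eqref{eq:boot}.

\medskip\noindent\textbf{Step 5: the supports.}
For $n<m$ we have $X_n^{1/2}+H_n\lesssim R^3\eta^{1/2}=o(1)\rho$. By the last assertion of Lemma \ref{lem:one}, property (d) is propagated for these rings. The particles of ring $m$ move radially by at most
\[
C\int_0^{T'}(X_m^{1/2}+H_m)\,\dd\tau\lesssim(C_1\varepsilon)^{1/2}+o(1).
\]
Also $\rho\lambda_nt\le\rho T_*=o(1)$ and $|d_n|\le Z_n\le C_1\varepsilon+o(1)$. For small $\varepsilon$ this improves the remaining conditions in $(\mathbf G_m)$.

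Hence all the estimates above hold on $[0,T]$. Since $|\mu|\ge1$ and $e^{\mu'T}=o(1)e^T$, \eqref{eq:signal} implies \eqref{eq:out}. Moreover $|P_m|\le\rho Z_m\le\rho$.

\medskip\noindent\textbf{Step 6: the resonant transfer.}
Let $m\geq1$. We apply \eqref{eq:b} to ring $m-1$, and insert \eqref{eq:Qg} and \eqref{eq:signal}. By \eqref{eq:boot}, \eqref{eq:Y} and \eqref{eq:Ij}, the right sides of \eqref{eq:b} and \eqref{eq:Qg} are $o(1)\eta\beta e^\tau$. With $c_2=\sigma c_1Q(E)$, we obtain
\[
q\frac{\dd b_{m-1}}{\dd\tau}=\mu_{(m-1)}b_{m-1}+\eta c_2\big(e^{\mu_{(m)}\tau}b_m(t_m)+r_2\big),\qquad|r_2|\le\frac{\beta e^\tau}{4|\mu|}+CC_0\beta e^{\mu'\tau}.
\]
Define
\[
\gamma_m=\frac{\eta c_2}{q\mu_{(m)}-\mu_{(m-1)}}=\frac{\eta c_2}{\delta\mu}\,(1+o(1)),\qquad\text{so that}\qquad|\gamma_m|\approx\frac\eta\delta .
\]
The function $\gamma_me^{\mu_{(m)}\tau}b_m(t_m)$ solves the equation with $r_2=0$. We have $q^{-1}\int_0^\tau e^{(\tau-\tau')/q}e^{\tau'}\dd\tau'\le e^\tau/\delta$, and $1/q-\mu'\geq(1-\mu')/2$. By (b), $|b_{m-1}(t_m)|\lesssim R^2\eta\beta$. Duhamel's formula therefore gives
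\begin{equation}\label{eq:duh2}
\big|b_{m-1}-\gamma_me^{\mu_{(m)}\tau}b_m(t_m)\big|\le\big(\tfrac14+o(1)\big)|\gamma_m|\beta e^\tau+C\big(R^2+C_0+\delta^{-1}\big)\eta\beta e^{\tau/q}.
\end{equation}
Since $e^{T/q}=o(1)e^T$, this proves \eqref{eq:transfer}.

\medskip\noindent\textbf{Step 7: the new state.}
Put $\beta'=|b_{m-1}(t_{m-1})|$. By \eqref{eq:transfer}, $\beta'\approx\eta\varepsilon/\delta$. We choose $\delta$ so small that $\beta'\geq A\eta$, and then $R$ so large that $\beta'\le R\eta$. By \eqref{eq:Z}, \eqref{eq:Y}, \eqref{eq:Ij} and \eqref{eq:duh2},
\[
Z_{m-1}(t_{m-1})\lesssim\big(\delta^{-1}+C_1+o(1)\big)\eta\varepsilon\lesssim\beta',
\]
where we used $C_1\delta\le1$. The constant in the last bound depends only on $\Theta$. We let $C_0$ be the largest of this constant, $1$ and $2\|E\|_{L^2}$. Thus the choice of the constants is not circular, and (a) holds.

For $1\le j<J$ we have
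\[
Z_{m-1-j}(t_{m-1})\le\mathcal B_{j+1}(T)\le(R\eta)^{j+1}\varepsilon\le R(R\eta)^j\beta',
\]
which is (b). Property (c) is \eqref{eq:frozen}, and (d) was shown in Step 5. Property (e) follows from $(\mathbf G_m)$ and $|P_m|\le\rho$. Finally $\lambda_{m-1}t_{m-1}\le T_*/q$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Consider the ball in $\XX$ with center $\omega^\flat$ and radius $r$. Take $a=r/C$, with $C\geq2$ so large that the sum in \eqref{eq:data} has norm at most $r/2$. Choose $l_0$ by Lemma \ref{lem:back}. The data \eqref{eq:data} with $\|h\|_{\XX}<c_*a$ form a ball of radius $c_*r/C$ inside the given one. We fix such a datum $\omega^{\mathrm{in}}$ and show that it is a branching datum.

\subsection{Passing to the limit}
The functions $\omega^{N,\zeta}$ are bounded in $L^\infty([0,\infty);\XX)$, and their velocities are bounded. So their time derivatives are bounded in $H^{-1}$. Hence they lie in a compact metrizable subset $\mathcal K$ of $C_{\mathrm{loc}}([0,\infty);L^2_{\mathrm{weak}})$, which is bounded in $L^\infty([0,\infty);\XX)$.

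Convergence in $\mathcal K$ implies locally uniform convergence of the velocities. Indeed, the part of the kernel near the origin is uniformly negligible by \eqref{eq:dyadic}, the part near infinity is uniformly negligible by the $L^1$ bound, and the rest belongs to $L^2$.

As $N\to\infty$ we have $\nu_N\to0$. The initial data converge to $\omega^{\mathrm{in}}$ in $L^s$ for $1\le s<p$, uniformly in $\zeta$. Therefore every limit point of $\omega^{N,\zeta}$ as $N\to\infty$ is a weak solution with datum $\omega^{\mathrm{in}}$, and it satisfies $\|\omega(t)\|_{L^s}\le\|\omega^{\mathrm{in}}\|_{L^s}$.

The sets $\Gamma_N=\{\omega^{N,\zeta}:|\zeta|=1\}$ are compact and connected. Along a subsequence they converge in the Hausdorff metric to a compact connected set $\Gamma\subset\mathcal K$ of weak solutions. A connected metric space with more than one point contains a continuum of points. Since $T_*/\lambda_m\to0$, it suffices to prove that, for every $m\geq0$, the elements of $\Gamma$ do not all coincide on $[0,T_*/\lambda_m]$.

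\subsection{An observable}
Fix $m$. Let $\chi$ be a smooth radial function with $\chi=1$ on $B_1$ and support in $B_2$, and put $\psi(y)=\bar y^2\chi(\rho^{1/4}y)$. For $\omega\in\mathcal K$ define $\hat z(t)$ and $\mathcal Q[\omega](t)$ by
\[
\frac{\dd\hat z}{\dd t}=(j_{l_m}*u[\omega])(\hat z),\quad\hat z(0)=x_0,\qquad
\mathcal Q[\omega](t)=\frac1{a_ml_m^2}\int\psi\Big(\frac{x-\hat z(t)}{l_m}\Big)\omega(x,t)\,\dd x .
\]
The fields $j_{l_m}*u[\omega]$ are uniformly Lipschitz. So $\omega\mapsto\mathcal Q[\omega]$ is continuous from $\mathcal K$ to $C([0,T_*/\lambda_m])$, and it depends only on the restriction of $\omega$ to this time interval.

Now let $N\geq m$ and $\omega=\omega^{N,\zeta}$. Starting from $t_N=0$, Proposition \ref{prop:step} defines times
\[
0=t_N<t_{N-1}<\dots<t_{m-1}\le T_*/\lambda_m ,
\]
which are continuous functions of $\zeta$. We compare $\mathcal Q[\omega]$ with $Q(f_m)$ at time $t_{m-1}$.

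Let $\hat y=(\hat z-z_m)/l_m$. On $[0,t_{m-1}]$ the conclusions of Lemma \ref{lem:outer} hold for $n=m$, and $Y_m\le\rho$. So \eqref{eq:U} and \eqref{eq:back3} give
\[
\lambda_m^{-1}\Big|\frac{\dd\hat y}{\dd t}\Big|\lesssim1+\sm|\hat y|\qquad\text{as long as }|\hat y|\le\rho^{-1/2}.
\]
Since $\sm T_*\lesssim\delta^{-1}$, we get $|\hat y|\le C_\delta T_*=o(1)\rho^{-1/4}$. Hence $\psi(y-\hat y)=\overline{(y-\hat y)}^{\,2}$ on the support of $f_m$, and $\psi(\cdot-\hat y)$ vanishes on the rings with $n<m$. We use $\int f_m=0$, $|P_m|\le\rho$, $\int\psi=0$ and \eqref{eq:back2}, and obtain
\begin{equation}\label{eq:obs}
\big|\mathcal Q[\omega](t_{m-1})-Q(f_m)(t_{m-1})\big|\lesssim\rho^{-1/4}\rho+\rho^{-1/2}\ee=o(1).
\end{equation}

\subsection{The winding number}
The loop $\zeta\mapsto b_N(0)=A\eta\zeta$ has winding number one around the origin. In Proposition \ref{prop:step}, $T$ is a continuous real function of $\zeta$. So the factor $e^{\mu_{(m)}T}$ has winding number zero, and the product $e^{\mu_{(m)}T}b_m(t_m)$ has modulus $\varepsilon$. By \eqref{eq:transfer} and induction, each of the loops $\zeta\mapsto b_n(t_n)$, $m\le n\le N$, has winding number one. By \eqref{eq:out} and \eqref{eq:obs}, the loop
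\[
\ell_N(\zeta)=\mathcal Q[\omega^{N,\zeta}]\big(t_{m-1}(\zeta)\big)
\]
has winding number one, and $|\ell_N|\geq\frac14|Q(E)|\varepsilon$.

Suppose that all elements of $\Gamma$ coincide on $[0,T_*/\lambda_m]$, and let $\mathcal Q_\infty(t)$ be their common observable. Along our subsequence, $\mathcal Q[\omega^{N,\zeta}]\to\mathcal Q_\infty$ uniformly in $t$ and $\zeta$. So for large $N$ the loop $\zeta\mapsto\mathcal Q_\infty(t_{m-1}(\zeta))$ avoids the origin and has winding number one. But the range of $\zeta\mapsto t_{m-1}(\zeta)$ is an interval, and $\mathcal Q_\infty$ does not vanish on it. Contracting this interval to a point shows that the winding number is zero.

This contradiction proves Theorem \ref{thm:main}. The union of the balls given by the theorem is open and dense, which proves Corollaries \ref{cor:sqg} and \ref{cor:euler}. \qed

\appendix
\section{Proof of Lemma \ref{lem:ring}}\label{sec:app}

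\noindent\textbf{Step 1: reduction to angular modes.}
Let $\mathcal Nw=-\frac1{2\pi}\log|\cdot|*w$ and $\gamma=-\Theta'$. For $\ell\geq1$,
\[
\mathcal N(fe^{\pm i\ell\vartheta})=e^{\pm i\ell\vartheta}G_\ell f,\qquad G_\ell f(r)=\int_0^\infty k_\ell(r,r')f(r')\,r'\dd r',\qquad k_\ell=\frac1{2\ell}\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^\ell .
\]
We have $\Omega=r^{-1}G_1\gamma$, and
\[
Lw=-\Omega\partial_\vartheta w+\frac\gamma r\partial_\vartheta\mathcal Nw,\qquad L^T\phi=\Omega\partial_\vartheta\phi-\mathcal N\Big(\frac\gamma r\partial_\vartheta\phi\Big).
\]
We use the following standard fact \cite[Sections IV.2 and V.3]{EN}. If a compact operator is added to the generator of a unitary group, then for each $\mu_2>0$ the spectrum in $\{\operatorname{Re}z\geq\mu_2\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover the semigroup is $O(e^{\mu_2s})$ on the complementary spectral subspace.

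The operator $L$ is real, commutes with rotations, and vanishes on radial functions. So it suffices to study the angular frequencies $\ell\geq1$. Write an eigenvalue as $z=-i\ell c$, so that $\operatorname{Re}z=\ell\operatorname{Im}c$. If $\operatorname{Im}c>0$, then $\Omega-c$ does not vanish. Hence every generalized eigenfunction has the form $\gamma(r)w(r)e^{i\ell\vartheta}$ with $w\in\mathcal H\triangleq L^2(|\gamma|r^2\dd r)$. On such functions $L$ acts as $-i\ell M_\ell$, where
\[
M_\ell w=\Omega w-r^{-1}G_\ell(\gamma w).
\]

\medskip\noindent\textbf{Step 2: the profile.}
Let $r_1=3^{-1/2}$ and let $\tau>0$ be small. Take $\gamma=-\gamma_0+\gamma_1-\gamma_2$, where $\gamma_0,\gamma_1,\gamma_2\geq0$ are smooth and supported in $[\tau,2\tau]$, $[r_1-\tau,r_1]$ and $[1-2\tau,1-\tau]$ respectively. We normalize $\int\gamma_1\,\dd r=1$. We fix the integrals of $\gamma_0$ and $\gamma_2$ by the two conditions
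\[
\int\gamma\,\dd r=0,\qquad\int\gamma\,r^2\,\dd r=0 .
\]
Then $\int\gamma_0\to\frac23$ and $\int\gamma_2\to\frac13$ as $\tau\to0$. The function $\Theta(r)=\int_r^\infty\gamma$ is supported in $[\tau,1-\tau]$ and has integral zero over $\RR^2$. We take $r_0=\tau/2$.

Decompose $\mathcal H$ according to the three intervals, and write $M_\ell=D_\ell+C_\ell$ for the diagonal and off-diagonal parts. Since $\gamma$ has a constant sign on each interval, $D_\ell$ is self-adjoint. By the Cauchy--Schwarz inequality, the block of $C_\ell$ between two intervals has norm at most an absolute constant times the supremum of $k_\ell$ on their product. For small $\tau$ it follows that every eigenvalue satisfies
\begin{equation}\label{eq:high}
\ell\operatorname{Im}c\le\ell\|C_\ell\|\le C\,(0.6)^\ell,
\end{equation}
with $C$ independent of $\tau$.

Now fix $\ell$ and let $\tau\to0$. The blocks of $C_\ell$ that involve the first interval tend to $0$. Let $\mathcal V\subset\mathcal H$ be the span of the indicator functions of the other two intervals. The kernel $k_\ell$ is continuous near their limit points $r_1$ and $1$. Also $\Omega\to\frac13$ on the second interval and $\Omega\to0$ on the third, uniformly. So, up to an error tending to $0$ in operator norm, $C_\ell$ maps $\mathcal V$ into $\mathcal V$ and vanishes on $\mathcal V^\perp$, and the two indicator functions are eigenvectors of the self-adjoint operator $D_\ell$. Thus, up to such an error, $M_\ell$ is the direct sum of a self-adjoint operator on $\mathcal V^\perp$ and the matrix
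\[
\frac1{2\ell}\begin{pmatrix}\frac{2\ell}3-1&r_1^{\ell+1}\\[2pt]-r_1^{\ell+1}&\frac13\end{pmatrix}
\]
on $\mathcal V$. The norms of the two indicator functions converge to positive limits.

The discriminant of the matrix in parentheses is $\frac49\big((\ell-2)^2-3^{1-\ell}\big)$. It is negative for $\ell=2$, and nonnegative for all other $\ell\geq1$. For $\ell=2$ the limit matrix has the simple eigenvalues $\frac1{12}\pm\frac i4r_1^3$.

Away from these two points and from the real axis, the resolvent of the direct sum is bounded uniformly in $\tau$. We apply a Neumann series and the continuity of Riesz projections to the finitely many $\ell$ for which \eqref{eq:high} does not give $\ell\operatorname{Im}c\le r_1^3/8$. For small $\tau$ we conclude that $M_2$ has one algebraically simple eigenvalue $c$ close to $\frac1{12}+\frac i4r_1^3$, and that all other eigenvalues of all the operators $M_\ell$ satisfy $\ell\operatorname{Im}c\le r_1^3/8$.

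We fix such a $\tau$. We multiply $\Theta$ by a constant, so that $\mu=-2ic$ has real part $1$. Then the spectrum of $L$ in $\{\operatorname{Re}z\ge\frac12\}$ consists of $\mu$ and $\bar\mu$.

\medskip\noindent\textbf{Step 3: the eigenfunctions.}
Let $E(r)e^{2i\vartheta}$ be the eigenfunction, and put $\Psi=G_2E$. Then
\[
-\Psi''-\frac{\Psi'}r+\frac{4\Psi}{r^2}=E=\frac{\gamma\Psi}{r(\Omega-c)} .
\]
This is a linear ODE for $\Psi$ with smooth coefficients on $(0,\infty)$. So $E$ is smooth, and $\Psi$ cannot vanish on an interval. For $r>1$ we have $\Psi=Q(E)/(8\pi r^2)$, whence $Q(E)\ne0$. For $r<r_0$, $\Psi$ is a nonzero multiple of $r^2$.

A direct computation shows that $\phi_*=c_0\Psi(\Omega-c)^{-1}e^{-2i\vartheta}$ satisfies $L^T\phi_*=\mu\phi_*$. Since the eigenvalue is algebraically simple, we can choose $c_0\neq0$ so that $\langle E,\phi_*\rangle=1$. This proves (i). For $g$ supported in $B_{r_0}$,
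\[
-\langle\uE[g]\cdot\nabla\Theta,\phi_*\rangle=-\Big\langle g,\mathcal N\Big(\frac\gamma r\partial_\vartheta\phi_*\Big)\Big\rangle=2ic_0\langle g,\Psi e^{-2i\vartheta}\rangle=c_1Q(g),
\]
with $c_1\neq0$. This proves (ii).

\medskip\noindent\textbf{Step 4: the growth bound.}
The spectral projection of $L$ onto $\{\mu,\bar\mu\}$ is $w\mapsto\langle w,\phi_*\rangle E+\langle w,\bar\phi_*\rangle\bar E$. If $\phi$ is a mode with frequency $\ell$, then so is $\phi^\perp$. By duality, $\phi(s)=e^{sL^T}\phi^\perp$ satisfies $\|\phi(s)\|_{L^2}\le C_\phi e^{s/2}$. Moreover
\[
\phi(s)=e^{i\ell\Omega s}\phi^\perp-i\ell\int_0^se^{i\ell\Omega(s-s')}\mathcal N\Big(\frac\gamma r\phi(s')\Big)\dd s' .
\]
The operator $\mathcal N(\frac\gamma r\,\cdot)$ maps $H^k(B_2)$ to $H^{k+2}(B_2)$. Multiplication by $e^{i\ell\Omega s}$ has norm at most $C_{k,\ell}(1+s)^k$ on $H^k(B_2)$. Using the formula twice, we get $\|\phi(s)\|_{H^4(B_2)}\le C_\phi(1+s)^8e^{s/2}$. By Sobolev embedding, (iii) holds with $\mu_1=\frac23$. \qed

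\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\`e, M. Colombo, C. De Lellis, V. Giri, M. Janisch and H. Kwon, \emph{Instability and non-uniqueness for the 2D Euler equations, after M. Vishik}, Annals of Mathematics Studies, Princeton University Press, 2024.

\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, arXiv:2608.16641.

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019), 1809--1874.

\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.

\bibitem{CCW} D. Chae, P. Constantin and J. Wu, \emph{Inviscid models generalizing the two-dimensional Euler and the surface quasi-geostrophic equations}, Arch. Ration. Mech. Anal. 202 (2011), 35--62.

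\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{Co1} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part I: A compactness criterion and the linear analysis}, arXiv:2610.30655.

\bibitem{Co2} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part II: The nonlinear construction}, arXiv:2611.10211.

\bibitem{Elg} T. M. Elgindi, \emph{Osgood's lemma and some results on the slightly supercritical 2D Euler equations for incompressible flow}, Arch. Ration. Mech. Anal. 211 (2014), 965--990.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{Fli} G. R. Flierl, \emph{On the instability of geostrophic vortices}, J. Fluid Mech. 197 (1988), 349--388.

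\bibitem{HQSZ1} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016), 909--948.

\bibitem{Lions} P.-L. Lions, \emph{Mathematical topics in fluid mechanics, Vol. 1}, Oxford University Press, 1996.

\bibitem{Lor} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus 21 (1969), 289--307.

\bibitem{MTXX} Q. Miao, C. Tan, L. Xue and Z. Xue, \emph{Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.

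\bibitem{TXX} C. Tan, L. Xue and Z. Xue, \emph{A revisit of patch solutions for the 2D Loglog-Euler type equation}, arXiv:2510.18759.

\bibitem{Gen} \emph{Uniqueness of Leray solutions to critical dissipative SQG for generic supercritical initial data}, preprint, arXiv:2612.15191.

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}
\end{document}
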